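# Inference in High-Dimensional Logistic Models with Unknown Covariance: A Phase Transition and the Exact Minimax Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately one coefficient of a logistic model can be estimated when the covariates are Gaussian with unknown covariance, no sparsity is assumed, and $p/n\to\kappa$. Suppose the covariance is known only up to a factor $K>1$ in the positive semidefinite order. Up to constants, the minimax error is $n^{-1/2}$ if $\kappa<1$, $(\log n/n)^{1/2}$ if $\kappa=1$, and $n^{-\omega/2}$ if $\kappa>1$. The exponent $\omega=\omega(\kappa,K)\in(0,1)$ is an explicit ratio of elliptic integrals. The same rates govern tests, confidence intervals, the conditional variance of a covariate, and signal and noise levels in linear models. In particular, once $\kappa>1$, no method achieves root-$n$ inference, however close $K$ is to one. The optimal rate is attained in polynomial time.

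## 1. Introduction

A logistic regression is usually fitted in order to say something about one coefficient while adjusting for the rest. When the number $p$ of variables is fixed and the sample size $n$ grows, likelihood theory gives a confidence interval of length $n^{-1/2}$, and the analyst need not know how the covariates are correlated. This paper asks when such an interval exists if $p$ is proportional to $n$, and what replaces it when it does not.

### 1.1 High-dimensional maximum-likelihood theory and its limits

Sur and Candès [21] found the bias and variance of the maximum likelihood estimate (MLE) for independent Gaussian covariates when $p/n\to\kappa>0$. Zhao, Sur and Candès [23] treated an arbitrary covariance $\Sigma$. They showed that, for coefficients of order $n^{-1/2}$,
$$\sqrt n\,\tau_j(\hat\beta_j-\alpha_\star\beta_j)/\sigma_\star\ \xrightarrow{\ d\ }\ \mathcal N(0,1),\qquad \tau_j^2=1/(\Sigma^{-1})_{jj}.$$
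Since $\tau_j$ can be estimated by regressing one covariate on the others, the resulting intervals need no knowledge of $\Sigma$. They do need the MLE to exist, which confines them to part of the range $\kappa<1/2$ [7].

Penalized estimators are defined beyond this boundary and have their own distributional theory; see [17, 20] for recent results. For $p>n$, however, the available root-$n$ procedures rest on one of the following assumptions.

1. The covariance is known, or known apart from one row and column [3, 4, 8, 9, 10, 11, 13].
2. The coefficients or the precision matrix are sparse [5, 6].
3. The signal is in generic position relative to the bulk eigenvectors of the design [16].

It is natural to hope that a better method would remove these assumptions, at least for well-conditioned $\Sigma$.

The closest earlier results concern the signal strength. For unknown well-conditioned $\Sigma$, Kong and Valiant [15] estimate it consistently from fewer than $p$ samples, and they identify the sample complexity at fixed accuracy up to constants in the exponent. Verzelen and Gassiat [22] rule out consistency when $p\ge n^{1+c}$. Chen, Liu and Mukherjee [11] give root-$n$ moment estimators of coefficients in generalized linear models, with $\Sigma$ known or with $p$ below $n$. The lower bounds for one coefficient in [5, 6] take effect when $p$ is of larger order than $n$. To our knowledge, neither the possibility of root-$n$ inference nor the optimal rate was known for a fixed $\kappa>1$.

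### 1.2 This paper

We observe $n$ independent pairs $(x_i,y_i)\in\mathbb R^p\times\{-1,1\}$, with $p=\lfloor\kappa n\rfloor$ and
$$x_i\sim\mathcal N(0,\Sigma),\qquad \mathbb P(y_i=1\mid x_i)=1/(1+e^{-x_i^\top\beta}).\tag{1.1}$$
Given a positive definite reference matrix $\Sigma_0$ and constants $K>1$ and $\gamma_0>0$, the parameter space is
$$\mathcal P=\{(\beta,\Sigma):\ K^{-1}\Sigma_0\preceq\Sigma\preceq\Sigma_0,\ \ \beta^\top\Sigma\beta\le\gamma_0^2\}.\tag{1.2}$$
When $\Sigma_0$ is a multiple of the identity, this is a class with bounded condition number. When $K$ is near one, it describes a covariance that is almost known.

We prove that the minimax error for one coefficient is, up to constant factors,
$$\varepsilon_n=\begin{cases}n^{-1/2},&\kappa<1,\\ (\log n/n)^{1/2},&\kappa=1,\\ n^{-\omega/2},&\kappa>1,\end{cases}\tag{1.3}$$
where
$$\omega=\frac{\mathcal I(1/\sqrt\kappa)}{\mathcal I(1)},\qquad \mathcal I(z)=\int_a^z\frac{d\xi}{\sqrt{\xi(\xi-a)(1-a\xi)}},\qquad a=\frac{1-1/K}{\sqrt\kappa}.\tag{1.4}$$

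The first line of (1.3) is essentially known [11]. The other two are the contribution of this paper. They have three consequences.

1. The boundary of root-$n$ inference is $\kappa=1$, whatever the bound on the signal strength. It differs from the boundary for existence of the MLE.
2. Beyond this boundary, a condition on the eigenvalues of $\Sigma$ cannot replace the assumptions listed above. Since $\omega<1$ for every $K>1$, a one percent uncertainty about $\Sigma$ already changes the rate.
3. A polynomial rate remains attainable for every $\kappa$ and $K$, and we identify it exactly.

### 1.3 Technical contributions

The lower bound uses a prior on $\Sigma$ that hides about $\log n$ directions in the precision matrix. The prior is chosen so that, given the covariates, these directions are exactly independent Gaussian vectors. A comparison of two high-dimensional mixtures then becomes a problem of rational approximation on the Marchenko–Pastur interval. We have not seen this device elsewhere.

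The estimator approximates $\Sigma^{-1}$ by a polynomial and estimates each power by a U-statistic. That idea comes from [15] and from higher-order influence functions [19]. What is new is a variance bound, sharp up to a constant, for polynomials of degree $\log n$. It identifies the norm in which the approximation must be measured.

Both bounds lead to one problem of analytic continuation in a slit disc. Exponents of this type also occur in population recovery [18] and in stable extrapolation [12].

Throughout, $c$ and $C$ are positive constants depending only on $(\kappa,K,\gamma_0)$, and $n$ is large. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm.

## 2. A stochastic representation

### 2.1 From a reference covariance to the identity

We consider a contrast $v^\top\beta$, normalized by $v^\top\Sigma_0^{-1}v=1$, and the conditional variance $\tau^2(v)=1/(v^\top\Sigma^{-1}v)$. Replace $x_i$ by $O\Sigma_0^{-1/2}x_i$, where $O$ is orthogonal and $O\Sigma_0^{-1/2}v=e_1$. This reduces every statement below to the case
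$$\Sigma_0=I,\qquad v=e_1,$$
which we assume in all proofs.

### 2.2 A stochastic representation of hidden directions

Write the design as $X=(X_1,Z)$, where $Z$ is $n\times d$ and $d=p-1$. Put $S=ZZ^\top/n$.

**Lemma 2.1.** *Fix $t_1,\dots,t_k>0$. Draw $V=(v_1,\dots,v_k)\in\mathbb R^{d\times k}$ from the density proportional to*
$$\det(I+V^\top V)^{-n/2}\exp\Big(-\frac n2\sum_l t_l|v_l|^2\Big).$$
*Given $V$, draw the rows of $Z$ independently from $\mathcal N(0,(I+VV^\top)^{-1})$. Then, given $Z$, the columns of $V$ are independent, and*
$$v_l\sim\mathcal N\big(0,(Z^\top Z+nt_lI)^{-1}\big),\qquad Zv_l\sim\mathcal N\big(0,S(S+t_lI)^{-1}\big).$$

*Proof.* The density of $Z$ given $V$ is proportional to
$$\det(I+V^\top V)^{n/2}\exp\Big(-\tfrac12\|Z\|_F^2-\tfrac12\sum_l|Zv_l|^2\Big).$$
The determinants cancel. The joint density therefore depends on $V$ only through $\prod_l\exp(-\frac12v_l^\top(Z^\top Z+nt_lI)v_l)$. Finally, $Z(Z^\top Z+ntI)^{-1}Z^\top=S(S+tI)^{-1}$. ∎

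Now fix $\nu\in\mathbb R^k$ and $\delta,\tau>0$. Put $b_l=|\nu_l|^{1/2}$ and $\tilde b_l=\operatorname{sign}(\nu_l)b_l$. With an independent $e\sim\mathcal N(0,I_n)$, set
$$X_1=ZVb+\tau e,\qquad \eta=(\delta/\tau)e-ZV\tilde b.\tag{2.1}$$
Given $V$, the rows of $X$ are independent and Gaussian. Eliminating $e$ shows that $\eta=X\beta$ for a vector $\beta=\beta(V)$ with $\beta_1=\delta/\tau^2$. Lemma 2.1 gives the following at once.

**Proposition 2.1.** *Given $Z$, the pair $(X_1,\eta)$ is centered Gaussian, and*
$$\operatorname{Cov}(X_1,\eta\mid Z)=R(S),\qquad R(s)=\delta-\sum_l\nu_l\frac{s}{s+t_l}.\tag{2.2}$$

If $\|R(S)\|_F$ is small, the data cannot distinguish $\beta$ from $-\beta$. This explains the transition. For $\kappa<1$, the matrix $S$ has a null space of dimension proportional to $n$, and $R(0)=\delta$ forces $\delta\lesssim n^{-1/2}$. For $\kappa>1$, the spectrum of $S$ avoids zero, so $R$ can be much smaller than $\delta$ on all of it.

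## 3. The minimax rate in high dimensions

### 3.1 The exponent

Let $\kappa>1$ and $z_0=1/\sqrt\kappa$, so that $0<a<z_0<1$. The number $\omega$ is the harmonic measure of the unit circle, seen from $z_0$, in the unit disc slit along $[0,a]$. It tends to $1$ as $\kappa\downarrow1$ or $K\downarrow1$, and to $0$ as $K\to\infty$.

As an example, the AR(1) covariance with parameter $0.5$ used in [23] has spectrum in $[1/3,3]$, which corresponds to $K=9$. For this class, (1.4) gives rates of about $n^{-0.36}$, $n^{-0.23}$ and $n^{-0.16}$ at $\kappa=1.2$, $2$ and $5$.

One family of functions drives both bounds.

**Lemma 3.1.** *There are $\rho>1$ and functions $f_n$, holomorphic near $\{|z|\le\rho\}$ and real on the real axis, with the following properties.*

1. *$|f_n|\le1$ on $[0,a]$, and $f_n(z_0)\asymp n^{\omega/2}$.*
2. *$|f_n|\le C\sqrt n$ on $|z|=1$, and $|f_n|\le n^C$ on $|z|=\rho$. Also, $|f_n|\ge c\sqrt n$ on $1-n^{-1/7}\le|z|\le\rho$.*
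3. *The zeros of $f_n$ in $|z|\le\rho$ are $k\asymp\log n$ simple points $\xi_l\in(0,a)$, with $|f_n'(\xi_l)|\ge ck$ and $a-\xi_l\ge ck^{-2}$.*

*Proof.* Let $E_\mu$ be the interior of the ellipse $\{\cosh(\mu+i\vartheta):\vartheta\in\mathbb R\}$. The hyperbolic length of $[-1,1]$ in $E_\mu$ varies continuously from $\infty$ to $0$ as $\mu$ grows. Choose $\mu$ so that it equals the hyperbolic length of $[0,a]$ in the unit disc.

The Riemann map $h$ from the disc to $E_\mu$ with $h(0)=-1$ and $h'(0)>0$ is real on the real axis and maps $[0,a]$ onto $[-1,1]$. The ellipse is an analytic curve, so $h$ extends univalently to a neighborhood of a closed disc of radius $\rho>1$.

Put $\phi=\operatorname{Re}\operatorname{arccosh}h\ge0$. It is harmonic off the slit, equals $0$ on the slit and $\mu$ on the unit circle, and exceeds $\mu$ outside the circle.

The Schwarz–Christoffel map $\mathcal I$ sends the upper half-plane to a rectangle, with $[0,a]$ and $[1/a,\infty]$ going to the two vertical sides. Inversion in the unit circle exchanges these sides. Hence $\operatorname{Re}\mathcal I$, extended by reflection in the real axis, is harmonic in the slit disc, equals $0$ on the slit, and equals $\mathcal I(1)$ on the circle. By uniqueness, $\phi(z_0)=\mu\omega$.

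Let $k=\lceil\log n/(2\mu)\rceil$ and $f_n=T_k\circ h$, where $T_k$ is the Chebyshev polynomial. Properties 1 and 2 follow from
$$\sinh(k\phi)\le|f_n|\le\cosh(k\phi)$$
and $kn^{-1/7}\to0$. Property 3 holds because $|T_k'|\ge k$ at the zeros of $T_k$, and these zeros lie at distance at least $ck^{-2}$ from $\pm1$. ∎

### 3.2 A single coefficient

**Theorem 3.1.** *Fix $\kappa>0$, $K>1$ and $\gamma_0>0$. For all large $n$, every $\Sigma_0$, and every $v$ with $v^\top\Sigma_0^{-1}v=1$,*
$$c\,\varepsilon_n\ \le\ \inf_{\hat T}\ \sup_{(\beta,\Sigma)\in\mathcal P}\big\{\mathbb E(\hat T-v^\top\beta)^2\big\}^{1/2}\ \le\ C\,\varepsilon_n,$$
*where the infimum is over all estimators. The same bounds hold with $\tau^2(v)$ in place of $v^\top\beta$.*

The upper bound is proved in Section 4. The lower bound follows by Le Cam's two-point argument from the next result, which is proved in Appendix A.

**Proposition 3.1.** *For every sufficiently small $\epsilon>0$ and all large $n$, there are two priors on $\mathcal P$ such that:*

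1. *$v^\top\beta=0$ under the first and $v^\top\beta=\epsilon\varepsilon_n$ under the second;*
2. *the resulting laws of the data are within $C\epsilon$ in total variation.*

*There are also two priors satisfying 2 under which $\tau^2(v)$ takes two fixed values that differ by at least $c\epsilon\varepsilon_n$.*

Under these priors, $\Sigma-\Sigma_0$ has rank $O(\log n)$. The obstruction therefore persists even if the analyst knows that the reference covariance is wrong in only a few directions.

### 3.3 Tests and confidence intervals

**Theorem 3.2.** *Fix $\alpha\in(0,1/2)$ and $\epsilon>0$, and allow the constants to depend on them.*

1. *Every test of $v^\top\beta=0$ with level $\alpha$ over $\mathcal P$ has power at most $\alpha+\epsilon$ at some point of $\mathcal P$ with $v^\top\beta=c\varepsilon_n$.*
2. *Some test with level $\alpha$ has power at least $1-\epsilon$ whenever $|v^\top\beta|\ge C\varepsilon_n$.*
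3. *Among intervals for $v^\top\beta$ with coverage at least $1-\alpha$ over $\mathcal P$, the smallest worst-case expected length is of order $\varepsilon_n$.*

*Proof.* Part 1 is immediate from Proposition 3.1. Under the first prior, a valid interval contains both $0$ and $c\varepsilon_n$ with probability at least $(1-2\alpha)/2$, provided $c$ is small. This gives the lower bound in part 3. Part 2 and the upper bound in part 3 follow from Theorem 3.1 and Markov's inequality. ∎

## 4. An optimal estimator

### 4.1 Estimating parameters

Let $\gamma^2=\beta^\top\Sigma\beta$ and $m=\mathbb E[y_ix_i]$, so that $|m|\le1$. Stein's lemma gives
$$m=\psi(\gamma^2)\Sigma\beta,\qquad \psi(\gamma^2)=\frac12\int\operatorname{sech}^2(\gamma u/2)\,d\Phi(u),$$
where $\Phi$ is the standard normal distribution function. Consequently,
$$v^\top\Sigma^{-1}m=\psi(\gamma^2)\,v^\top\beta,\qquad m^\top\Sigma^{-1}m=q(\gamma^2):=\gamma^2\psi(\gamma^2)^2.\tag{4.1}$$
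On $[0,\gamma_0^2]$, the function $\psi$ is Lipschitz and bounded below, and so is
$$q'(\gamma^2)=\frac{\psi(\gamma^2)}2\int u^2\operatorname{sech}^2(\gamma u/2)\,d\Phi(u).$$

It is therefore enough to estimate $u^\top\Sigma^{-1}w$ for $u,w\in\{v,m\}$ with error $O(\varepsilon_n)$. Indeed, clip the estimate of $m^\top\Sigma^{-1}m$ to the range of $q$, invert $q$, and solve the first equation in (4.1). For $\tau^2(v)$, clip the estimate of $v^\top\Sigma^{-1}v$ to $[1,K]$ and take its reciprocal. These maps are Lipschitz, and $|v^\top\beta|\le\sqrt K\gamma_0$, so the error stays $O(\varepsilon_n)$.

For a real polynomial $g(\zeta)=\sum_{j\le J}g_j\zeta^j$, define
$$\hat F(g)=\sum_{j\le J}g_j\operatorname{Ave}\Big[\hat u^\top(I-x_{i_1}x_{i_1}^\top)\cdots(I-x_{i_j}x_{i_j}^\top)\hat w\Big].\tag{4.2}$$
Here $\hat u=v$ if $u=v$, while $\hat u=y_ix_i$ for a further index $i$ if $u=m$. The same rule defines $\hat w$. The average is over all ordered tuples of distinct indices, so $\mathbb E\hat F(g)=u^\top g(I-\Sigma)w$.

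### 4.2 Accuracy

Put
$$r=\begin{cases}\sqrt\kappa,&\kappa\ge1,\\ 1-(1-\sqrt\kappa)/K,&\kappa<1,\end{cases}\qquad \|g\|_r^2=\sum_jg_j^2r^{2j}.$$
Thus $\|g\|_r$ is the root mean square of $g$ on the circle $|\zeta|=r$.

**Theorem 4.1.** *Suppose that $K^{-1}I\preceq\Sigma\preceq I$, that $y_i$ depends on $x_i$ only through $x_i^\top\beta$, and that $\mathbb Ey_i^4\le C_1$. If $J\le C_1\log n$, then*
$$\operatorname{Var}\hat F(g)\le C\|g\|_r^2/n,$$
*where $C$ depends only on $(\kappa,K,C_1)$.*

The proof is in Appendix B. It remains to choose $g$.

*Proof of the upper bound in Theorem 3.1.* The bias of $\hat F(g)$ is at most the supremum of $|g(\zeta)-(1-\zeta)^{-1}|$ over $[0,1-1/K]$.

If $\kappa\le1$, take $g=\sum_{j\le J}\zeta^j$ with $J=\lceil K\log n\rceil$. The bias is at most $K/n$. The quantity $\|g\|_r^2$ is bounded when $\kappa<1$ and equals $J+1$ when $\kappa=1$.

If $\kappa>1$, consider
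$$g_*(\zeta)=\frac{1-f_n(\zeta/\sqrt\kappa)/f_n(z_0)}{1-\zeta}.$$
The singularity at $\zeta=1$ is removable. By Lemma 3.1, $g_*$ is within $Cn^{-\omega/2}$ of $(1-\zeta)^{-1}$ on $[0,1-1/K]$, and $|g_*|\le Cn^{(1-\omega)/2}$ on $|\zeta|=r$.

Since $|g_*|\le n^C$ on $|\zeta|=\rho r$, its Taylor polynomial $g$ of some degree $J=O(\log n)$ is within $1/n$ of $g_*$ on $|\zeta|\le r$. The squared bias and the variance of $\hat F(g)$ are then both $O(n^{-\omega})$. ∎

### 4.3 Computation

The sums in (4.2) can be evaluated to sufficient accuracy by color coding [1], used as in [14]. Color the observations independently with $J+2$ colors. Keep only tuples with distinct colors, and divide by the probability that a tuple is kept, which is at least $e^{-(J+2)}$. Dynamic programming over sets of colors computes the result in time $2^Jn^{O(1)}=n^{O(1)}$.

Given the data, this estimate is unbiased for $\hat F(g)$. The weight of a tuple depends only on its set of indices, and any two evaluations of a symmetrized kernel have a nonnegative expected product. For each monomial, the second moment therefore grows by a factor of at most $e^{2(J+2)}$. By Theorem 4.1, the total second moment is $n^{O(1)}$. Averaging polynomially many independent colorings makes the additional variance at most $1/n$.

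## 5. Unlabeled data and linear models

An analyst may have additional unlabeled covariate vectors, such as a reference panel. They improve the exponent exactly as much as labeled ones do.

**Corollary 5.1.** *Suppose each label is observed independently of the data with a known probability $\pi\in(0,1]$. Theorems 3.1 and 3.2 continue to hold, with $n$ counting all rows and with constants depending also on $\pi$.*

*Proof.* Deleting labels cannot invalidate a lower bound. For the upper bound, replace $y_i$ by $y_i\mathbf 1\{\text{observed}\}/\pi$. This preserves $m$ and the hypotheses of Theorem 4.1. ∎

**Corollary 5.2.** *Let $y_i=x_i^\top\beta+\sigma e_i$, with independent standard normal errors, $(\beta,\Sigma)\in\mathcal P$, and $\sigma\in[\sigma_-,\sigma_+]$, where $0<\sigma_-<\sigma_+$. The minimax root mean squared error is of order $\varepsilon_n$ for each of $v^\top\beta$, $\sigma^2$ and $\gamma^2=\beta^\top\Sigma\beta$.*

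*Proof.* Here $m=\Sigma\beta$ is bounded, $m^\top\Sigma^{-1}m=\gamma^2$, and $\mathbb Ey_i^2=\gamma^2+\sigma^2$. Section 4 gives all three upper bounds.

The lower bound for $v^\top\beta$ is that of Appendix A, with a constant noise scale. For $\sigma^2$, use the two priors for $\tau^2(v)$ in that appendix, with $\tau=\sigma_-$. Treat $X_1$ as the response, and take as covariates $Z$ and one independent standard normal column.

When $\kappa\ge1$, the bound transfers to $\gamma^2$, because $\gamma^2+\sigma^2$ can be estimated at the rate $n^{-1/2}=o(\varepsilon_n)$. When $\kappa<1$, take $\Sigma=I$ and compare $\beta=\frac12\gamma_0e_1$ with $\beta=(\frac12\gamma_0+cn^{-1/2})e_1$. ∎

## 6. Discussion

With Gaussian covariates and an unknown covariance, root-$n$ inference on a prescribed coefficient is possible exactly when $\kappa<1$. Beyond that point, the best rate is given by (1.3) and (1.4).

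The results are worst-case statements, and they leave several questions open.

- We do not identify the leading constant, and our estimator uses $\Sigma_0$, $K$ and $\gamma_0$.
- The best rate near a particular covariance may depend on its spectrum.
- The lower bound concerns a prescribed contrast. It does not exclude coverage guarantees that hold only on average over coordinates.
- In the logistic model, we prove only an upper bound for the signal strength.
- The lower bound passes to any larger class of covariate distributions, but the upper bound uses Gaussianity.

## Appendix A. Proof of Proposition 3.1

We use the Davidson–Szarek bound [24]. If $N_1\le N_2$, then with probability at least $1-2e^{-u^2/2}$, all singular values of an $N_1\times N_2$ standard Gaussian matrix lie within $\sqrt{N_1}+u$ of $\sqrt{N_2}$.

### A.1 Choice of the poles

**Lemma A.1.** *There are $k=O(\log n)$, $\delta\asymp\varepsilon_n$, and numbers $t_l>0$, $\nu_l\in\mathbb R$ and $\bar\theta_l\in(0,K-1)$, such that*
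$$\sum_l\frac{|\nu_l|}{K-1-\bar\theta_l}\le C.\tag{A.1}$$
*Moreover, under the law in Lemma 2.1, with probability tending to one,*
$$V^\top V\preceq\operatorname{diag}(\bar\theta_l)\qquad\text{and}\qquad\|R(S)\|_F\le C.\tag{A.2}$$

*Proof.* If $\kappa<1$, take $k=0$ and $\delta=n^{-1/2}$.

In the other two cases we will have $t_l\ge c$, and we use two common facts. First, Lemma 2.1 gives $\operatorname{Var}(v_l^\top v_{l'}\mid Z)\le C/n$. Hence
$$\mathbb E\big\|V^\top V-\operatorname{diag}\big(\operatorname{tr}(Z^\top Z+nt_lI)^{-1}\big)\big\|_F^2\le Ck^2/n.\tag{A.3}$$
Second, $Z=Z_0(I+VV^\top)^{-1/2}$, where $Z_0$ is standard Gaussian and independent of $V$. If $\Pi_V$ is the projection onto the column span of $V$, then
$$Z_0(I-\Pi_V)Z_0^\top\preceq nS\preceq Z_0Z_0^\top.\tag{A.4}$$
The outer matrices are Wishart with $d-k$ and $d$ degrees of freedom.

**The case $\kappa>1$.** Define
$$t(\zeta)=\sqrt\kappa\,(\zeta+1/\zeta)-\kappa-1,\qquad F(\zeta)=\frac{(a-\zeta)(1-\zeta^2)}{(\zeta-z_0)f_n(\zeta)}.$$
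Let $\xi_l$ be the zeros of $f_n$, and set
$$t_l=t(\xi_l),\qquad \nu_l=\operatorname{Res}_{\xi_l}F,\qquad \delta=-\operatorname{Res}_{z_0}F.$$
The function $t$ decreases on $(0,1)$ and vanishes at $z_0$, so $t_l\ge t(a)>0$. Lemma 3.1 gives
$$\delta\asymp n^{-\omega/2},\qquad |\nu_l|\le C(a-\xi_l)/k.\tag{A.5}$$

By (A.4) and the Davidson–Szarek bound, with probability tending to one every eigenvalue $s$ of $S$ satisfies $|\sqrt s-\sqrt\kappa|\le1+n^{-1/3}$. Such an $s$ equals $-t(z)$ for some $z$ with $\big||z|-1\big|\le Cn^{-1/6}$, and then
$$\frac1{s+t(\zeta)}=\frac{\zeta}{\sqrt\kappa\,(\zeta-z)(\zeta-1/z)}.$$

Integrate $F(\zeta)/(s+t(\zeta))$ over $|\zeta|=\rho$. By Lemma 3.1, the integral is $O(n^{-1/2})$.

For $z\ne\pm1$, the residue at $z$ is $z^2F(z)/(\sqrt\kappa(z^2-1))$. This is also $O(n^{-1/2})$, because $F$ contains the factor $1-\zeta^2$. The same holds at $1/z$. The remaining residues sum to
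$$-\frac\delta s+\sum_l\frac{\nu_l}{s+t_l}=-\frac{R(s)}s.$$
Therefore $|R(s)|\le Cn^{-1/2}$, and this extends by continuity to $z=\pm1$. It follows that $\|R(S)\|_F\le C$.

Next we locate $V^\top V$. For $t\ge t(a)$, let $\hat\theta=\operatorname{tr}(Z_0^\top Z_0+ntI)^{-1}$. Write $z_i$ for the rows of $Z_0$, and put
$$q_i=z_i^\top(Z_0^\top Z_0-z_iz_i^\top+ntI)^{-1}z_i.$$
Conditioning on the other rows gives $\mathbb E(q_i-\hat\theta)^2\le C/n$. The Sherman–Morrison formula gives $nt\hat\theta+\sum_iq_i/(1+q_i)=d$. Thus, uniformly in $t$,
$$t\hat\theta+\frac{\hat\theta}{1+\hat\theta}=\kappa+O_{L^2}(n^{-1/2}).$$
As a function of $\hat\theta\ge0$, the left side has derivative at least $t(a)$. When $t=t_l$, it equals $\kappa$ at
$$\theta_l=\frac{\sqrt\kappa\,\xi_l}{1-\sqrt\kappa\,\xi_l}.$$
Hence $\hat\theta=\theta_l+O_{L^2}(n^{-1/2})$.

The matrix $Z^\top Z-Z_0^\top Z_0$ has rank at most $2k$. By interlacing, replacing $Z_0$ with $Z$ changes $\hat\theta$ by $O(k/n)$. Together with (A.3), this gives
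$$\|V^\top V-\operatorname{diag}(\theta_l)\|=O_P(k/\sqrt n).$$
Finally, $K-1-\theta_l\ge\sqrt\kappa(a-\xi_l)\ge ck^{-2}$. So $\bar\theta_l=(\theta_l+K-1)/2$ satisfies (A.2), and (A.1) follows from (A.5).

**The case $\kappa=1$.** Take $k=\lfloor c_1\log n\rfloor$, with $c_1$ small, and set
$$\delta=\sqrt{k/n},\qquad t_l=\frac{4(1+l/k)}{K-1},\qquad \bar\theta_l=\frac{K-1}2.$$
Since $\operatorname{tr}(Z^\top Z+nt_lI)^{-1}\le(K-1)/4$, the first part of (A.2) follows from (A.3).

With $U_{k-1}$ the Chebyshev polynomial of the second kind, define
$$R(s)=\delta\,\frac{U_{k-1}(1-s/5)}k\prod_{l=1}^k\frac{t_l}{s+t_l}.$$
Then $R(0)=\delta$, and the partial fraction expansion of $R(s)/s$ puts $R$ in the form (2.2). Its coefficients satisfy
$$|\nu_l|\le\delta\,|U_{k-1}(1+t_l/5)|\,\frac{(2k)^{k-1}}{(l-1)!\,(k-l)!}\le\delta C^k.$$
This proves (A.1) when $c_1$ is small.

For $0\le s\le5$, we have $R(s)^2\le\delta^2\min\{1,5/(k^2s)\}$. Let $s_1\le\dots\le s_n$ be the eigenvalues of $S$. We apply (A.4), Cauchy interlacing for a principal submatrix of size $n-j+1$, and the Davidson–Szarek bound. With probability tending to one, $s_n\le5$ and, for all $j\ge n/k$,
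$$\sqrt{ns_j}\ge\sqrt{d-k}-\sqrt{n-j+1}-n^{1/4}\ge\frac j{3\sqrt n}.$$
On this event,
$$\|R(S)\|_F^2\le\delta^2\Big(\frac nk+\frac{45n^2}{k^2}\sum_{j\ge n/k}j^{-2}\Big)\le C.\qquad ∎$$

### A.2 The two priors

Set $\tau^2=(1+1/K)/2$. Multiply $(\delta,\nu)$ by a common factor so that $2\delta/\tau^2=\epsilon\varepsilon_n$. The sum in (A.1), the sum $\sum_l|\nu_l|$, and the bound on $\|R(S)\|_F$ all become at most $C\epsilon$.

**The parameters lie in $\mathcal P$.** Suppose that $V^\top V\preceq\operatorname{diag}(\bar\theta_l)$. Consider any model $X_1=ZVb+\tilde\tau e$ with $b_l^2\le|\nu_l|$ and $\tau^2\le\tilde\tau^2\le\tau^2+\delta$. For $(u,w)\in\mathbb R\times\mathbb R^d$ and $w'=V^\top w$, the quadratic form of $\Sigma^{-1}$ is
$$\tilde\tau^{-2}(u-b^\top w')^2+|w|^2+|w'|^2.\tag{A.6}$$

For small $\epsilon$, we have $\tilde\tau^2+|b|^2\le1$. By Cauchy–Schwarz, $u^2\le\tilde\tau^{-2}(u-b^\top w')^2+|w'|^2$. Thus (A.6) is at least $u^2+|w|^2$.

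In the other direction, $\sum_l(w_l')^2/\bar\theta_l\le|w|^2$. Cauchy–Schwarz gives
$$(u-b^\top w')^2\le\Big(\frac1K+\sum_l\frac{b_l^2\bar\theta_l}{K-1-\bar\theta_l}\Big)\Big(Ku^2+(K-1)|w|^2-|w'|^2\Big).$$
The first factor is at most $\tau^2$ for small $\epsilon$. So (A.6) is at most $K(u^2+|w|^2)$, and $K^{-1}I\preceq\Sigma\preceq I$.

Let $\beta$ be as in (2.1). Since $V^\top(I+VV^\top)^{-1}V\preceq I$,
$$\beta^\top\Sigma\beta\le\delta^2/\tau^2+\sum_l|\nu_l|\le C\epsilon.$$
The two coefficient vectors we compare are
$$\beta^\pm=\pm\beta+(\delta/\tau^2)e_1.$$
Their first coordinates are $\epsilon\varepsilon_n$ and $0$. Both satisfy the signal bound in (1.2) when $\epsilon$ is small.

**The data are indistinguishable.** A standard logistic variable has the law of $\sigma e'$, where $e'$ is standard normal and $\sigma/2$ independently has the Kolmogorov distribution [2]. In particular, $\mathbb E\sigma^{-2}<\infty$. We may therefore write
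$$y_i=\operatorname{sign}(x_i^\top\beta^\pm+\sigma_ie_i').$$
Under either hypothesis, the data are the same function of
$$Z,\qquad(\sigma_i)_i,\qquad X_1,\qquad Y=(\pm\eta_i+\sigma_ie_i')_i.$$
The first two objects have the same law under both.

Given them, Proposition 2.1 shows that $(X_1,Y)$ is centered Gaussian. Its diagonal covariance blocks satisfy $\Omega_1\succeq\tau^2I$ and $\Omega_2\succeq\operatorname{diag}(\sigma_i^2)$, and they do not depend on the sign. Its off-diagonal block is $\pm R(S)$.

Put $H=\Omega_2^{-1/2}R(S)\Omega_1^{-1/2}$. Each of the two laws has Kullback–Leibler divergence $-\frac12\log\det(I-HH^\top)$ from the product of its marginals. This is at most $\|H\|_F^2$ when $\|H\|_F\le1/2$. By Pinsker's inequality, the two laws are within $2\|H\|_F$ in total variation, and this bound is trivial when $\|H\|_F>1/2$. Moreover,
$$\mathbb E\big[\|H\|_F^2\mid Z\big]\le\tau^{-2}\,\mathbb E[\sigma^{-2}]\,\|R(S)\|_F^2.$$
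By (A.2), the unconditional distance is at most $C\epsilon+o(1)$.

Conditioning the prior on $V^\top V\preceq\operatorname{diag}(\bar\theta_l)$ changes this distance by $o(1)$ and places both priors on $\mathcal P$. This proves the first assertion.

**The conditional variance.** Take $\beta=0$ and compare the choices
$$(\tilde\tau^2,b_l^2)=(\tau^2+\delta,\ \max\{-\nu_l,0\})\qquad\text{and}\qquad(\tilde\tau^2,b_l^2)=(\tau^2,\ \max\{\nu_l,0\}).$$
By Lemma 2.1, given $Z$, the two laws of $X_1$ are centered Gaussian. Their covariances dominate $\tau^2I$ and differ by $R(S)$. Their total variation distance is therefore at most $C\|R(S)\|_F$, and we conclude as before. ∎

## Appendix B. Proof of Theorem 4.1

**Step 1: expansion along paths.** Put $A=I-\Sigma$ and $G(\zeta)=(\zeta-A)^{-1}$. All contour integrals are over $|\zeta|=r$, which encloses the spectrum of $A$. For an eigenvalue $\lambda\in[1/K,1]$ of $\Sigma$, the definition of $r$ gives
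$$|\zeta-1+\lambda|\ge r-1+\lambda\ge\sqrt\kappa\,\lambda.$$
Hence $N(\zeta)=\Sigma^{1/2}G(\zeta)\Sigma^{1/2}$ satisfies
$$\|N(\zeta)\|\le\kappa^{-1/2},\qquad\|N(\zeta)\|_F^2\le p/\kappa\le n.\tag{B.1}$$

In (4.2), substitute $I-x_ix_i^\top=A-\Delta_i$, where $\Delta_i=x_ix_i^\top-\Sigma$, and $y_ix_i=m+(y_ix_i-m)$. Expand, and average out the unused indices. Since $G(\zeta)=\sum_{j\ge0}A^j\zeta^{-j-1}$, the terms containing $j$ of the matrices $\Delta_i$ combine into averages of
$$\frac{(-1)^j}{2\pi i}\oint g\,G\Delta_{i_1}G\cdots\Delta_{i_j}G\,d\zeta.$$

Let $\chi_i=(\Sigma^{-1/2}x_i,y_i)\in\mathbb R^{p+1}$ and $D_i=\chi_i\chi_i^\top-\mathbb E\chi_i\chi_i^\top$. Pad $p$-dimensional vectors and matrices with zeros. Up to factors $\Sigma^{1/2}$, both $\Delta_i$ and $y_ix_i-m$ are blocks of $D_i$. It follows that $\hat F-\mathbb E\hat F$ is a sum of at most four real random variables of the form
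$$\mathcal E=\sum_M\pm\operatorname{Ave}\frac1{2\pi i}\oint g(\zeta)\,\mathsf u(\zeta)^\top D_{i_1}N(\zeta)D_{i_2}\cdots N(\zeta)D_{i_M}\mathsf w(\zeta)\,d\zeta.\tag{B.2}$$
The sum runs over a subset of $\{1,\dots,J+2\}$. The vector $\mathsf u(\zeta)$ is either $\Sigma^{1/2}G(\zeta)u$ or the last basis vector, and similarly for $\mathsf w(\zeta)$. Both are bounded on the contour.

**Step 2: Gaussian comparison.** Let $\Pi$ be the projection onto the span of $(\Sigma^{1/2}\beta,0)$ and the last basis vector. Then $(I-\Pi)\chi_i$ is standard Gaussian on its subspace and independent of $\Pi\chi_i$. Also, $\mathbb E|\Pi\chi_i|^4\le C$.

For a symmetric matrix $Q$, split $\chi_i^\top Q\chi_i$ according to the blocks defined by $\Pi$. The three resulting terms are uncorrelated, so
$$\operatorname{Var}(\chi_i^\top Q\chi_i)\le2\|\Lambda Q\Lambda\|_F^2,\qquad\Lambda=I+C\Pi.$$
The right side is the variance of $\operatorname{tr}(Q\Lambda W\Lambda)$, where $W$ is a centered symmetric Gaussian matrix with
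$$\mathbb EW_{ab}W_{cd}=\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}.$$

The variable $\mathcal E$ is affine in each of the independent centered matrices $D_i$. Replacing them one at a time by independent copies $\Lambda W_i\Lambda$ can therefore only increase $\mathbb E\mathcal E^2$.

We absorb the factors $\Lambda$ into $N$, $\mathsf u$ and $\mathsf w$, keeping the same names. Put $Y=\mathsf w\mathsf u^\top$. Since $\Pi$ has rank at most two, (B.1) gives, on the contour,
$$\|N\|_F^2\le P:=n+C,\qquad \|N\|^2\le B,\qquad\|Y\|^2\le B,\tag{B.3}$$
for a constant $B\ge1$.

**Step 3: counting pairings.** Define the real tensor
$$\mathcal T_M=\frac1{2\pi i}\oint g\ \mathsf u\otimes N^{\otimes(M-1)}\otimes\mathsf w\ d\zeta,$$
which has $2M$ slots. Terms with different $M$ in (B.2) are orthogonal. Writing $(n)_M=n(n-1)\cdots(n-M+1)$, Wick's formula gives
$$\mathbb E\mathcal E^2\le\sum_M\frac1{(n)_M}\sum_\sigma\langle\mathcal T_M,\sigma\mathcal T_M\rangle.\tag{B.4}$$
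The inner sum is over the $2^MM!$ permutations of the slots that preserve the pairing $\{1,2\},\{3,4\},\dots,\{2M-1,2M\}$.

Let $\pi_0$ be the other pairing $\{2,3\},\{4,5\},\dots,\{2M,1\}$. Its last pair carries the rank-one matrix $Y$, and each other pair carries $N$. For fixed values of the two contour variables, the contraction in (B.4) is a product of traces. There is one trace for each loop formed by $\pi_0$ and $\sigma\pi_0$.

Consider a loop with $j$ pairs from each pairing. By (B.3), it contributes at most $PB^{j-1}$ in absolute value if it contains no $Y$, and at most $B^j$ if it contains one or both copies of $Y$. Suppose there are $L$ loops, of which $L_Y\in\{1,2\}$ contain a copy of $Y$. Then
$$|\langle\mathcal T_M,\sigma\mathcal T_M\rangle|\le r^2\|g\|_r^2\,(B/P)^{L_Y}B^M(P/B)^L.\tag{B.5}$$

The permutations that preserve both pairings form a dihedral group of order $2M$. We distinguish three cases.

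1. Two elements of this group fix the pair $\{2M,1\}$. Together they contribute at most $2\|\mathcal T_M\|^2$, where the norm is Euclidean.
2. The other $2M-2$ elements have $L=M$ and $L_Y=2$. By (B.5), they contribute at most $CMP^{M-2}\|g\|_r^2$.
3. Each pairing $\pi\ne\pi_0$ equals $\sigma\pi_0$ for at most $2M$ permutations $\sigma$.

For the third case, use the classical identity $\sum_\pi x^{L(\pi_0,\pi)}=x(x+2)\cdots(x+2M-2)$, in which the sum is over all pairings. With $x=P/B$, these terms contribute at most
$$C\|g\|_r^2\,\frac MP\Big[\prod_{j=0}^{M-1}(P+2Bj)-P^M\Big]\le CM^3P^{M-2}\|g\|_r^2.$$

Since $M=O(\log n)$, we have $P^M/(n)_M\le C$. Thus
$$\mathbb E\mathcal E^2\le\frac Cn\sum_{M\ge1}\frac{\|\mathcal T_M\|^2}{P^{M-1}}+\frac{C(\log n)^4}{n^2}\|g\|_r^2.\tag{B.6}$$

**Step 4: summing over the path length.** This step adapts the proof of Littlewood's subordination theorem. On the contour, $\tilde N=N/\sqrt P$ has Frobenius norm at most one, and its Laurent series contains only negative powers of $\zeta$.

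Set $F_0=\zeta g\,\mathsf u\otimes\mathsf w$. Up to a reordering of slots, $\mathcal T_M/P^{(M-1)/2}$ is the constant Laurent coefficient of $F_0\otimes\tilde N^{\otimes(M-1)}$. Define recursively
$$F_{j+1}=(F_j)_+\otimes\tilde N,$$
where the subscript $+$ keeps only the strictly positive powers.

By induction, $F_0\otimes\tilde N^{\otimes j}-F_j$ contains only negative powers. The constant coefficient of $F_j$ therefore has norm $\|\mathcal T_{j+1}\|/P^{j/2}$. With $L^2$ norms taken on the contour, Parseval's identity gives
$$\|F_{j+1}\|_{L^2}^2\le\|(F_j)_+\|_{L^2}^2\le\|F_j\|_{L^2}^2-\frac{\|\mathcal T_{j+1}\|^2}{P^j}.$$
Summing over $j$,
$$\sum_{M\ge1}\frac{\|\mathcal T_M\|^2}{P^{M-1}}\le\|F_0\|_{L^2}^2\le C\|g\|_r^2.$$
Together with (B.6), this proves the theorem. ∎
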